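\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fD}{\mathfrak{D}}
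\newcommand{\tX}{\widetilde{X}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oD}{\overline{\Delta}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title[Affine lines and the Beauville--Bogomolov decomposition]{Affine lines and the Beauville--Bogomolov decomposition of a log Calabi--Yau pair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a log canonical Calabi--Yau pair. We prove that either the affine lines in its klt locus sweep out a divisor, or the pair has a Beauville--Bogomolov decomposition: after a crepant birational modification and a quasi-\'etale cover, its klt locus is, in codimension one, a torus bundle over a $K$--trivial variety with canonical singularities. In the second case, the general fibers of the Albanese morphism of $X$ are crepant birational. No group action is assumed; the torus is constructed from rational curves. The same method shows that a smooth affine variety $V$ whose affine lines sweep out no divisor has a finite \'etale cover on which a torus of dimension $\dim V-\overline{\kappa}(V)$ acts effectively.
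\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\bC$.

By the Beauville--Bogomolov theorem and its singular version \cite{HP19}, a projective klt variety with numerically trivial canonical class has a quasi-\'etale cover which is a product of an abelian variety, irreducible Calabi--Yau varieties and irreducible symplectic varieties. For log canonical pairs one would like to add a single new kind of factor, the algebraic torus. This is too optimistic. Bernasconi, Filipazzi, Patakfalvi and Tsakanikas \cite{BFPT} found log canonical $K$--trivial varieties whose general Albanese fibers are not even birational to each other. Further pathologies appear in \cite{CG25,Gue26}.

R\"osler \cite{Ros26} showed that birational isotriviality of the Albanese morphism is restored if a torus acts on the pair and its dimension is the codimension of a minimal log canonical center. This leaves open where such a torus should come from, and what obstructs the decomposition in general. We show that the obstruction is always a divisor swept out by affine lines.

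\begin{definition}\label{def:linefree}
An \emph{affine line} in a variety $U$ is the image of a non-constant morphism $\bA^1\to U$. A curve $C\subseteq U$ is \emph{vertical} if it is contracted by every dominant rational map from $U$ to a non-uniruled projective variety that is defined at the generic point of $C$. We say that $U$ is \emph{line-free in codimension one} if there is no prime divisor of $U$ whose general point lies on a vertical affine line.
\end{definition}

Verticality only weakens the hypothesis. It allows us to ignore the rational curves in a non-uniruled factor, such as a K3 surface.

\begin{thmletter}\label{thmA}
Let $(X,\Delta)$ be a log Calabi--Yau pair whose klt locus is line-free in codimension one. Then there are a crepant birational model $(\oX,\oD)$ with $\oD$ reduced, a Galois quasi-\'etale cover $(\tX,\tD)\to(\oX,\oD)$, a torus $\bT\subseteq\Aut(\tX)$ preserving $\tD$, and a $\bT$--invariant fibration $p\colon\tX\to Z$ such that
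\begin{enumerate}
\item $Z$ has canonical singularities and $K_Z\sim0$;
\item $\tX\setminus\tD\to Z$ is affine, and it is a principal $\bT$--bundle outside closed subsets of codimension at least two in the source and in the target.
\end{enumerate}
Moreover, with $e=\dim\bT$, the pair $(\tX,\tD)$ is crepant birational to
\[
Z\times(\bP^1,\{0\}+\{\infty\})^e,
\]
and its minimal lc centers have codimension $e$.
\end{thmletter}

The klt decomposition applies to $Z$. So, birationally and up to a finite cover, the factors of $(X,\Delta)$ are a torus and the three classical ones. Conversely, (1) and (2) imply that $\tX\setminus\tD$ is line-free in codimension one, because its vertical curves lie in fibers of $p$. Hence Theorem \ref{thmA} characterizes the pairs that have such a decomposition, up to crepant birational maps and quasi-\'etale covers.

The last assertion of Theorem \ref{thmA} says that $(\tX,\tD)$ satisfies R\"osler's hypothesis. The torus need not act on $X$ itself (Example \ref{ex:cover}). Nevertheless we obtain isotriviality for the original pair, with the boundary included.

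\begin{thmletter}\label{thmB}
Let $(X,\Delta)$ be as in Theorem \ref{thmA}. Then every translation of $\Alb_X$ lifts to a crepant birational self-map of $(X,\Delta)$. In particular, two general fibers of $\alb_X$ are crepant birational.
\end{thmletter}

Thus every log Calabi--Yau pair whose general Albanese fibers vary birationally contains a divisor swept out by affine lines, whatever its dimension, singularities and coefficients.

The method is not confined to Kodaira dimension zero. For affine varieties it gives the following.

\begin{thmletter}\label{thmC}
Let $V$ be a smooth affine variety that is line-free in codimension one. Then $\overline{\kappa}(V)\geq0$, and some finite \'etale cover $\tV$ of $V$ carries an effective action of a torus of dimension $\dim V-\overline{\kappa}(V)$. Outside a closed subset of codimension at least two, the orbits are closed and the stabilizers are finite. If $\overline{\kappa}(V)=0$, then $\tV$ is a torus.
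\end{thmletter}

The last statement is the affine counterpart of the conjecture that a projective $K$--trivial manifold without rational curves is an \'etale quotient of an abelian variety. Our results say nothing about that conjecture, since for a klt pair the torus in Theorem \ref{thmA} is trivial.

Let us compare with earlier work. Lu--Zhang \cite{LZ17} and Svaldi \cite{Sva19} deduce the nefness of $K_X+\Delta$ from the absence of affine lines in all strata. Structure theorems involving torus bundles have been obtained from flatness of the logarithmic tangent bundle \cite{DLB22}, and Zhu \cite{Zhu26} describes log Calabi--Yau pairs under assumptions on the quasi-Albanese morphism. We assume nothing about vector fields, differential forms or fundamental groups.

We do not describe the pairs that do contain divisors of lines. The natural next step is the following question, which we leave open.

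\begin{question}
Suppose that the vertical affine lines are not Zariski dense in the klt locus of a log Calabi--Yau pair. Is the pair crepant birational to a finite quotient of a product $Z\times(\bP^1,\{0\}+\{\infty\})^e$ as in Theorem \ref{thmA}?
\end{question}

\subsection{Strategy of proof}

A theorem of Koll\'ar and Xu reduces Theorem \ref{thmA} to the case of a fibration $X\to Y$ with fibers of Fano type such that $X\setminus\Delta$ is affine over $Y$. By a recent theorem of Z.~Xu, the smooth locus of a general fiber contains very free rational curves $f\colon\bP^1\to X$.

Fix the divisor $f^*\Delta$ on $\bP^1$. Since $K_X+\Delta$ has degree zero on $f$, only finitely many deformations of $f$ then send $0$ to a given general point. Hence $f(0)\mapsto f'(0)$ is a multivalued vector field on $X$, which we call a \emph{velocity}. The main point is that \emph{a velocity is logarithmic along $\Delta$ and has poles only along divisors swept out by affine lines}. The first claim follows from the existence of logarithmic pluricanonical forms. The second is proved by rescaling. This is an algebraic version of Zalcman's lemma \cite{Zal75}, close in spirit to the bend-and-break arguments of \cite[Section 5]{KM99} and to Jelonek's theorem on non-properness sets \cite{Jel93}.

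If there are no such divisors, the positivity theorem of Campana and P\u{a}un forces the velocities to trivialize the relative logarithmic tangent sheaf. They then become single-valued on a quasi-\'etale cover, where they generate the torus action. Theorem \ref{thmB} follows from a computation in group cohomology.

\subsection{Notation}
\begin{itemize}
\item A \emph{log Calabi--Yau pair} is a projective lc pair $(X,\Delta)$, with $\Delta$ an effective $\bQ$--divisor, such that $K_X+\Delta\equiv0$. Then $K_X+\Delta\sim_{\bQ}0$ by \cite{Gon13}. Its \emph{klt locus} is the complement of the union of its lc centers.
\item A \emph{fibration} is a projective surjective morphism of normal varieties with connected fibers. A \emph{quasi-\'etale cover} is a finite surjective morphism of normal varieties that is \'etale in codimension one. Boundaries are pulled back along such covers.
\item A projective variety $P$ is \emph{of Fano type} if there is a klt pair $(P,B)$ with $-(K_P+B)$ ample.
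\item A birational map is a \emph{birational contraction} if its inverse contracts no divisor.
\item We write $\overline{\kappa}$ for the logarithmic Kodaira dimension and $z$ for the coordinate on $\bP^1$.
\end{itemize}

\section{Preliminaries}

\subsection{Vertical curves}

\begin{lemma}\label{lem:vertical}
Let $U$ be a normal variety.
\begin{enumerate}
\item Suppose that $U$ is line-free in codimension one, and let $U'\to U$ be an open immersion, a finite surjective morphism, or a small birational morphism. Then $U'$ is line-free in codimension one.
\item Consider an irreducible family of rational curves, not necessarily complete, that dominates $U$. Let $\Gamma\subseteq U\times U$ be the closure of the set of pairs of points lying on a general member. Then every curve $C$ with $C\times C\subseteq\Gamma$ is vertical. In particular, the closure of a one-dimensional orbit of $\bG_a$ or $\bG_m$ is vertical.
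\end{enumerate}
\end{lemma}

\begin{proof}
In (1), a prime divisor of $U'$ dominates a prime divisor of $U$. A vertical affine line through its general point is not contracted, and its image is again vertical.

For (2), let $\rho$ be a dominant rational map to a non-uniruled projective variety. It contracts the general member of the family. So $\rho(y)=\rho(y')$ on a dense subset of $\Gamma$, and hence at every point of $\Gamma$ where both sides are defined. The last assertion is the case of the family of orbits.
\end{proof}

\subsection{Rational curves}

We use two recent existence theorems.

\begin{theorem}[{\cite[Theorem 1.1 and the consequence stated after it]{Xu26}}]\label{thm:Xu}
The smooth locus of a klt Fano variety contains a very free rational curve.
\end{theorem}

The same then holds for any variety $P$ of Fano type. Indeed, the anticanonical model of a small $\bQ$--factorialization of $P$ is a klt Fano variety $P_1$, and $P\dashrightarrow P_1$ is a birational contraction. A general deformation of a very free curve in the smooth locus of $P_1$ avoids any given subset of codimension two \cite[II.3.7]{Kol96}. So it lies in the locus where $P_1$ is isomorphic to $P$.

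The second theorem is the logarithmic bend-and-break conjectured in \cite{KM99} and proved by Chen and Tseng. We combine it with the description of the pseudoeffective cone in \cite{BDPP}.

\begin{theorem}[{\cite[Theorem 1.1]{CT26}}]\label{thm:CT}
Let $W$ be a smooth projective variety and $D$ a reduced snc divisor. If $K_W+D$ is not pseudoeffective, then $W\setminus D$ has a dominating family of affine lines.
\end{theorem}

By Lemma \ref{lem:vertical}, $W\setminus D$ is then not line-free in codimension one.

\subsection{Minimal model program and positivity}

\begin{theorem}[{\cite[Theorem 49]{KX16}}]\label{thm:KX}
Let $(X,\Delta)$ be a dlt log Calabi--Yau pair. There are a crepant birational map $\phi\colon(X,\Delta)\dashrightarrow(\oX,\oD)$ to a log Calabi--Yau pair and a fibration $q\colon\oX\to Y$ such that
\begin{enumerate}
\item $\lfloor\oD\rfloor$ is the support of an effective $q$--ample divisor;
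\item every lc center of $(\oX,\oD)$ dominates $Y$;
\item $\phi^{-1}$ is an open immersion of $\oX\setminus\lfloor\oD\rfloor$ into $X\setminus\lfloor\Delta\rfloor$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{CP19}}]\label{thm:CP}
Let $W$ be a smooth projective variety and $D$ a reduced snc divisor with $K_W+D$ pseudoeffective. Then $-c_1(\cF)$ is pseudoeffective for every saturated subsheaf $\cF\subseteq T_W(-\log D)$.
\end{theorem}

\begin{lemma}\label{lem:exceptional}
Let $\varphi\colon W\dashrightarrow X$ be a birational contraction of normal projective varieties with $W$ smooth. Let $B_+,B_-$ be effective divisors on $W$ without common components. If $B_-$ is $\varphi$--exceptional and $B_--B_+$ is pseudoeffective, then $B_+=0$.
\end{lemma}

\begin{proof}
Pull back both divisors to a resolution of $\varphi$. The pullback of $B_-$ is exceptional over $X$. Intersecting with a general complete intersection curve of $X$ shows that the pullback of $B_+$ is exceptional too. A pseudoeffective exceptional divisor is effective, by Lazarsfeld's appendix to \cite{KL09}. Thus $B_-\geq B_+$.
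\end{proof}

\section{Proofs of the main theorems}

We first construct the torus in a setting that covers both Theorem \ref{thmA} and Theorem \ref{thmC}.

\begin{setup}\label{setup}
Let $(X,\Delta)$ be a projective lc pair of dimension $n$, with $\Delta$ reduced and $K_X+\Delta$ semiample. Let $q\colon X\to Y$ be a fibration whose general fiber $P$ is of Fano type, has dimension $e$, and satisfies $(K_X+\Delta)|_P\equiv0$. Let $V\supseteq X\setminus\Delta$ be a variety that is line-free in codimension one, and assume that one of the following holds:
\begin{enumerate}
\item[(a)] $V=X\setminus\Delta$, and $V\to Y$ is affine;
\item[(b)] $V$ is smooth and affine, $X\setminus\Delta$ is open in $V$, and $(X,\Delta)$ is the result of an MMP on a log smooth compactification of $V$.
\end{enumerate}
In both cases there is a log smooth projective pair $(W,D)$, with $D$ reduced and $K_W+D$ pseudoeffective, and a birational contraction $\varphi\colon W\dashrightarrow X$ such that $\varphi_*D=\Delta$ and $W\setminus D$ is an open subset of $V$ with complement of codimension at least two. In case (a), take a log resolution and add all exceptional divisors to the boundary. In case (b), take the given compactification.
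\end{setup}

\subsection{Velocities}

Assume that $e>0$. By Theorem \ref{thm:Xu}, the smooth locus of $q$ contains a rational curve that is very free in a general fiber. Let $H$ be the open subset of the corresponding component of $\Hom(\bP^1,X)$ consisting of the maps $f$ to the smooth locus of $q$ such that $f^*T_{X/Y}$ is ample and $f(0)\notin\Delta$. All these maps are contracted by $q$. Put
\[
d=\deg f^*\Delta=-\deg f^*K_X.
\]
Then $H$ is smooth of dimension $n+d$. The evaluation $f\mapsto f(0)$ is smooth. Since $H^1(\bP^1,f^*T_{X/Y}(-2))=0$, the map $f\mapsto f'(0)$ dominates the total space of $T_{X/Y}$.

For $y\in V$ we choose an affine neighborhood $V_y$ as follows. In case (a) it is the preimage of an affine neighborhood of $q(y)$, and in case (b) it is $V$.

\begin{lemma}\label{lem:rescale}
Let $R=\bC[[s]]$ and $K=\bC((s))$. Let $f\in H(K)$ be such that $f^*\Delta$ is a divisor $\Sigma$ defined over $\bC$, and such that $f(0)$ has a limit $y\in V$ as $s\to0$. Suppose that for some $g\in\cO(V_y)$, some Taylor coefficient of $g\circ f$ at $z=0$ does not lie in $R$. Then $y$ lies on a vertical affine line of $V$.
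\end{lemma}

\begin{proof}
As $f$ is contracted by $q$, it maps $\bP^1_K\setminus\Sigma$ to $V_y$. Let $g_1,\ldots,g_r$ generate $\cO(V_y)$. Since $\Sigma$ is defined over $\bC$ and does not contain $0$, we can write
\[
g_i\circ f=\frac{P_i(z)}{Q(z)},\qquad P_i=\sum_k b_{ik}z^k\in K[z],\qquad Q\in\bC[z],\quad Q(0)=1.
\]
All $b_{i0}$ lie in $R$, and by assumption some $b_{ik}$ does not. Hence
\[
\mu=\max_{i,\ k\geq1}\frac{-\ord_s b_{ik}}{k}
\]
is positive. After extracting a root of $s$, we may assume that $\mu$ is an integer.

Substitute $z=s^\mu w$. All polynomials $P_i(s^\mu w)$ have coefficients in $R$, and at least one of them is non-constant modulo $s$. Moreover $Q(s^\mu w)\equiv1$ modulo $s$. So $w\mapsto f(s^\mu w)$ extends to a morphism to $V_y$ on a neighborhood of the special fiber of $\bA^1_R$. Its restriction to that fiber is a non-constant morphism $\ell\colon\bA^1\to V$ with $\ell(0)=y$. Any two points of this line are the limit of two points on a curve of the family $H$. It is therefore vertical by Lemma \ref{lem:vertical}(2).
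\end{proof}

\begin{lemma}\label{lem:finite}
The morphism
\[
\psi\colon H\to X\times\Sym^d\bP^1,\qquad f\mapsto(f(0),f^*\Delta),
\]
is dominant and generically finite.
\end{lemma}

\begin{proof}
Both sides have dimension $n+d$, so it suffices to prove generic finiteness. If it fails, then for every general $y\in X$ there is a curve in $H$ along which $f(0)=y$ and $f^*\Delta$ is constant. The Taylor coefficients of the functions $g\circ f$, for $g\in\cO(V_y)$, are regular functions on this curve. They are not all constant, so one of them has a pole on the smooth completion. By Lemma \ref{lem:rescale}, $y$ lies on a vertical affine line. This contradicts the hypothesis on $V$.
\end{proof}

Consequently, for general $\Sigma\in\Sym^d\bP^1$, every irreducible component $M$ of $\{f\in H\mid f^*\Delta=\Sigma\}$ is dominant and generically finite over $X$ via $f\mapsto f(0)$. The assignment $f\mapsto f'(0)$ is an element of $T_{X/Y}\otimes\bC(M)$.

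\begin{definition}
A \emph{velocity} is the image of such an element in $T_{X/Y}\otimes\overline{\bC(X)}$ under a $\bC(X)$--embedding of $\bC(M)$ into $\overline{\bC(X)}$.
\end{definition}

The set of velocities is stable under the Galois group of $\bC(X)$. So its span is defined by a subsheaf of $T_{X/Y}$. This subsheaf contains $f'(0)$ for a Zariski dense set of $f\in H$. It follows that \emph{the velocities span $T_{X/Y}\otimes\overline{\bC(X)}$}.

Call a prime divisor of $W$ \emph{good} if it meets $W\setminus D$ or is the strict transform of a component of $\Delta$. Every divisor of $V$ or of $X$ is good, and the divisors that are not good are $\varphi$--exceptional.

\begin{lemma}\label{lem:regular}
Let $\xi$ be a velocity, defined over a finite extension $L$ of $\bC(X)$, and let $\pi\colon W'\to W$ be the normalization in $L$. Then $\xi$ is a regular section of $\pi^*T_W(-\log D)$ at the generic point of every prime divisor $E'$ lying over a good divisor $E$.
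\end{lemma}

\begin{proof}
We may enlarge $L$ so that it contains the field $\bC(M)$ from which $\xi$ comes.

Suppose first that $E$ is a divisor of $V$ and that $\xi$ has a pole along $E'$. Let $y\in E$ be general. Then for some $g\in\cO(V_y)$ the function $\xi(g)=(g\circ f)'(0)$ has a pole along $E'$. A general arc through a point of $E'$ over $y$ gives an element $f\in H(\bC((s)))$ to which Lemma \ref{lem:rescale} applies. So $y$ lies on a vertical affine line, a contradiction.

Now suppose that $E$ is a component of $\Delta$. Since $K_X+\Delta$ is semiample, there is a section $\theta\in H^0(X,m(K_X+\Delta))$ that does not vanish along $E$. As $(X,\Delta)$ is lc, $\theta$ is a logarithmic pluricanonical form on $X^{\mathrm{sm}}\setminus\Delta$. Replace $M$ by a smooth variety over it with function field $L$. Choose a log smooth compactification $(\overline{M},\partial M)$ on which $E'$ appears as a divisor, necessarily contained in $\partial M$. Consider the universal map
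\[
\Phi\colon(\bP^1\setminus\Sigma)\times M\to X^{\mathrm{sm}}\setminus\Delta.
\]
Logarithmic forms pull back to logarithmic forms. So $\Phi^*\theta$ is a regular section of the $m$-th symmetric power of the bundle of logarithmic $n$--forms on $\bP^1\times\overline{M}$. Contract each factor with $\partial/\partial z$ and restrict to $z=0$. Since $0\notin\Sigma$, the result is a regular section
\[
\eta\in H^0\big(\overline{M},\Sym^m\Omega^{n-1}_{\overline{M}}(\log\partial M)\big).
\]
By the chain rule, $\eta$ is obtained by contracting each factor of $\theta$ with $\xi$ and then pulling back along $\Phi(0,-)$.

At the generic point of $E'$, the map $\Phi(0,-)$ induces an isomorphism between the pullback of $\Omega^1_X(\log\Delta)$ and $\Omega^1_{\overline{M}}(\log\partial M)$. Hence the contraction of $\theta$ with $\xi$ is a regular section of the pullback of $\Sym^m\Omega_X^{n-1}(\log\Delta)$ there. As $\theta$ generates $\cO_X(m(K_X+\Delta))$ along $E$, this means that $\xi^m$, and hence $\xi$, is regular.
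\end{proof}

\subsection{Construction of the torus}

\begin{proposition}\label{prop:torus}
In Setup \ref{setup}, there is a Galois quasi-\'etale cover $(\tX,\tD)\to(X,\Delta)$ with the following properties. Here $\tV$ denotes the normalization of $V$ in $\bC(\tX)$.
\begin{enumerate}
\item The cover $\tV\to V$ is quasi-\'etale. If $K_X+\Delta\sim_{\bQ}0$, then $K_{\tX}+\tD\sim0$.
\item The identity component $\bT$ of the group of automorphisms of $(\tX,\tD)$ over $Y$ is a torus of dimension $e$, and it acts on $\tV$.
\item Outside a closed subset of $\tV$ of codimension at least two, the orbits of $\bT$ are closed and have dimension $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $e=0$, take the index one cover when $K_X+\Delta\sim_{\bQ}0$, and the trivial cover otherwise. Assume $e>0$.

Choose velocities $\xi_1,\ldots,\xi_e$ that form a basis of $T_{X/Y}\otimes\overline{\bC(X)}$, and a finite Galois extension $L$ of $\bC(X)$ over which they are defined. If $K_X+\Delta\sim_{\bQ}0$, we also require $L$ to contain the function field of the index one cover, which is quasi-\'etale because $\Delta$ is reduced. Let $\pi\colon W'\to W$ and $X'\to X$ be the normalizations in $L$. Let $\cF\subseteq T_W(-\log D)$ be the saturated subsheaf that agrees generically with $T_{X/Y}$.
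\medskip

\noindent\textbf{Claim 1:} \textit{The $\xi_i$ form a basis of $\pi^*\cF$ at the generic point of every prime divisor lying over a good divisor.}
\medskip

\noindent\textit{Proof of Claim 1:} By Lemma \ref{lem:regular}, the $\xi_i$ are regular along these divisors. So is the rational section $\sigma=\xi_1\wedge\cdots\wedge\xi_e$ of $\pi^*\det\cF$. Write $\pi_*\divi(\sigma)=B_+-B_-$ with $B_\pm$ effective and without common components. Then $B_-$ has no good component, so it is $\varphi$--exceptional. By Theorem \ref{thm:CP},
\[
B_--B_+\equiv-(\deg\pi)\,c_1(\cF)
\]
is pseudoeffective. Lemma \ref{lem:exceptional} gives $B_+=0$. Over a good divisor $\sigma$ has no poles, so it has no zeros there either.\hfill$\blacksquare$
\medskip

Let $\ft$ be the $\bC$--vector space spanned by $\xi_1,\ldots,\xi_e$.
\medskip

\noindent\textbf{Claim 2:} \textit{The space $\ft$ is stable under $\Gal(L/\bC(X))$. The inertia group of a prime divisor $E'$ lying over a good divisor acts trivially on it.}
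\medskip

\noindent\textit{Proof of Claim 2:} A Galois conjugate of $\xi_j$ is again a velocity. Write it as $\sum_i c_i\xi_i$ with $c_i\in L$. By Lemma \ref{lem:regular} and Claim 1, the $c_i$ have no poles on the normal projective variety $X'$, so they are constant. Thus $\ft$ is stable.

By Claim 1, the evaluation map $\ft\to\cF\otimes\bC(E')$ is injective. It is equivariant for the inertia group of $E'$, which acts trivially on the target.\hfill$\blacksquare$
\medskip

Let $\tX$ be the quotient of $X'$ by the normal subgroup generated by all these inertia groups. Then $\tX\to X$ is Galois and quasi-\'etale, and (1) holds. By Claim 2, the $\xi_i$ descend to $\tX$. They are vector fields tangent to $\tD$ and to the fibers over $Y$. By Claim 1, any other vector field with these properties is a combination of the $\xi_i$ with regular, hence constant, coefficients. So $\ft$ is the Lie algebra of $\bT$, and $\dim\bT=e$.

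A general orbit of $\bT$ has dimension $e$, so it is open in a component of a general fiber of $\tX\to Y$. This component is a quasi-\'etale cover of $P$. It is therefore of Fano type, and rationally connected by \cite{Zha06}. Hence $\bT$ has no non-trivial abelian variety as a quotient, and so it is linear. It contains no copy of $\bG_a$, since $\tV$ is line-free in codimension one by Lemma \ref{lem:vertical}. Thus $\bT$ is a torus.

In case (a), $\bT$ acts on $\tV=\tX\setminus\tD$. In case (b), the vector fields in $\ft$ are regular on the normal affine variety $\tV$ by Lemma \ref{lem:regular}. So the subring $\cO(\tV)$ of the rational $\bT$--module $\cO(\tX\setminus\tD)$ is stable under $\ft$, and hence under $\bT$. This proves (2).

By Claim 1, the orbits have dimension $e$ outside a subset of $\tV$ of codimension at least two. Note that $\tV$ is affine, or affine over $Y$. If the orbit of $y\in\tV$ is not closed, the Hilbert--Mumford criterion gives a one-parameter subgroup $\lambda$ such that $\lim_{t\to0}\lambda(t)\cdot y$ exists and lies outside the orbit. Then $y$ lies on a vertical affine line. The set of points with non-closed orbit is constructible, so it has codimension at least two. This proves (3).
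\end{proof}

\subsection{The decomposition}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a dlt modification $(X_1,\Delta_1)\to(X,\Delta)$ such that the preimage of the non-klt locus is $\lfloor\Delta_1\rfloor$; see \cite[Theorem 3.4]{Sva19}. Then $X_1\setminus\lfloor\Delta_1\rfloor$ is small over the klt locus of $(X,\Delta)$. Apply Theorem \ref{thm:KX} to $(X_1,\Delta_1)$ to get $q\colon(\oX,\oD)\to Y$, and put $V=\oX\setminus\lfloor\oD\rfloor$. This variety is affine over $Y$, and it is line-free in codimension one by Lemma \ref{lem:vertical}.

The boundary $\oD$ is reduced. Indeed, take a log resolution $W$ of $(\oX,\oD)$, and let $D$ be the sum of the strict transform of $\lfloor\oD\rfloor$ and the exceptional divisors. If $\oD\neq\lfloor\oD\rfloor$, then $K_W+D$ has negative degree on a general complete intersection curve of $\oX$. This is excluded by Theorem \ref{thm:CT}.

Let $A$ be an effective $q$--ample divisor with support $\oD$. Since $V$ is klt, the pair $(\oX,\oD-\varepsilon A)$ is klt for small $\varepsilon>0$. So the general fiber of $q$ is of Fano type, and we are in case (a) of Setup \ref{setup}. Take $(\tX,\tD)$, $\tV=\tX\setminus\tD$ and $\bT$ from Proposition \ref{prop:torus}, and let $p\colon\tX\to Z$ be the Stein factorization of $\tX\to Y$. Every lc center of $(\tX,\tD)$ dominates $Z$.

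We first identify $Z$ with the relative quotient $\tV/\!\!/\bT$. The morphism $\tV/\!\!/\bT\to Z$ is affine. It is birational because the general fiber of $p$ has a dense orbit. Every prime divisor of $Z$ is dominated by a prime divisor of $\tX$, and the latter is not a component of $\tD$. So the image of $\tV/\!\!/\bT$ contains all codimension one points of the normal variety $Z$. Hence $\tV/\!\!/\bT=Z$.

The union $\tV^\circ$ of the closed orbits of dimension $e$ is therefore the preimage in $\tV$ of an open subset $Z^\circ\subseteq Z$, and the fibers of $\tV^\circ\to Z^\circ$ are single orbits. By Proposition \ref{prop:torus}(3), the complements of $\tV^\circ$ and $Z^\circ$ have codimension at least two.

Let $\Omega$ be a generator of $\cO_{\tX}(K_{\tX}+\tD)$. It is $\bT$--invariant, because logarithmic forms inject into the cohomology of $\tV^{\mathrm{sm}}$, on which the connected group $\bT$ acts trivially. An effective torus action is generically free, so $\tX$ is equivariantly birational to $Z\times\bT$. In this description
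\begin{equation}\label{eq:form}
\Omega=\omega\wedge\frac{dt_1}{t_1}\wedge\cdots\wedge\frac{dt_e}{t_e}
\end{equation}
for a rational top form $\omega$ on $Z$. If $\omega$ had a pole along a divisor $B$ on a smooth model of $Z$, then $B\times\bT$ would be an lc place of $(\tX,\tD)$ whose center does not dominate $Z$. So $\omega$ is regular on every smooth model.

Up to a constant, $p^*\omega$ is the contraction of $\Omega$ with a basis of $\ft$. Hence it vanishes at no codimension one point of $\tV^\circ$. It follows that, over the generic point of every prime divisor of $Z$, the morphism $\tV^\circ\to Z^\circ$ is smooth and $\omega$ does not vanish. Therefore $K_Z\sim0$, and $Z$ has canonical singularities. This proves (1).

After removing a subset of codimension at least two from $Z^\circ$, we may assume that $Z^\circ$ and $\tV^\circ\to Z^\circ$ are smooth. The stabilizer of a point of $\tV^\circ$ is finite, and it acts trivially on the orbit and on $Z^\circ$. So it acts trivially on the tangent space, and is trivial. This proves (2).

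Equation \eqref{eq:form} gives the crepant birational map to the product. Finally, a minimal lc center has codimension at most $e$ since it dominates $Z$, and at least $e$ by \cite[Section 2.2]{Ros26}.
\end{proof}

\subsection{The Albanese morphism}

\begin{proof}[Proof of Theorem \ref{thmB}]
We keep the notation of the previous proof. The Galois group $G$ of $\tX\to\oX$ normalizes $\bT$. So it acts on $Z$ and on the cocharacter lattice $N$ of $\bT$.

The morphism $\alb_X$ is a fibration by \cite[Theorem 1.5]{BFPT}. The induced map $\tX\dashrightarrow\Alb_X$ is $\bT$--invariant, and $Z$ has rational singularities. So this map factors through a surjective $G$--invariant morphism $\beta\colon Z\to\Alb_X$.

Since $Z$ is canonical and $K_Z\sim0$, the group $\Aut^0(Z)$ is an abelian variety acting transitively on $\Alb_Z$; see \cite[Section 8]{Kaw85}. Thus there is a surjective homomorphism $\lambda\colon\Aut^0(Z)\to\Alb_X$ with $\beta(h\cdot x)=\beta(x)+\lambda(h)$. It is invariant under conjugation by $G$. Let $J\subseteq\Aut^0(Z)$ be the image of the homomorphism $h\mapsto\sum_{g\in G}ghg^{-1}$. Then $J$ is an abelian variety that commutes with $G$, and $\lambda(J)=\Alb_X$.

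We show that every $h\in J$ lifts to a birational self-map of $\tX$ commuting with $\bT$ and $G$. Put $K=\bC(Z)$. The generic fiber of $\tV\to Z$ is a $G$--equivariant $\bT$--torsor. Choose a rational section $s$. The equivariant torsor is classified by the class
\[
c\in H^1(G,N\otimes K^*)
\]
of the cocycle $g\mapsto g(s)/s$, and we must show that $h^*c=c$.

As $\tV\to Z$ is a principal bundle in codimension one, $s$ has a well-defined divisor $\fD\in N\otimes\Div(Z)$, where $\Div(Z)$ is the group of Weil divisors. We have $\divi(g(s)/s)=g\fD-\fD$. So the class $[\fD]\in N\otimes\Cl(Z)$ is $G$--invariant. The image of $c$ in $H^1(G,N\otimes(K^*/\bC^*))$ is $\delta[\fD]$, where $\delta$ is the connecting map of
\[
0\to N\otimes(K^*/\bC^*)\to N\otimes\Div(Z)\to N\otimes\Cl(Z)\to0.
\]
The map $h\mapsto h^*[\fD]-[\fD]$ is a homomorphism $J\to(N\otimes\Cl(Z))^G$. Indeed, on a $J$--equivariant resolution $Z'$ of $Z$, each of its coordinates comes from a morphism $J\to\operatorname{Pic}^0(Z')$ preserving the origins.

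The group $J$ is divisible, while $H^1(G,-)$ is killed by $|G|$. Hence $\delta(h^*[\fD]-[\fD])=0$. So $h^*c-c$ lies in the image of $H^1(G,N\otimes\bC^*)$, on which $J$ acts trivially. Therefore $h\mapsto h^*c-c$ is a homomorphism, and it vanishes for the same reason.

The resulting lift of $h$ preserves $\Omega$ by \eqref{eq:form}. It descends to a crepant birational self-map of $(X,\Delta)$ lying over the translation by $\lambda(h)$. This proves the first assertion.

For the second, restrict to a dense open subset of $\Alb_X$ over which $(X,\Delta)$ has a simultaneous log resolution. The pairs of points with crepant birational fibers form a countable union of constructible subsets of $\Alb_X\times\Alb_X$, because graphs of birational maps are parametrized by countably many varieties. This union contains a dense open subset of every translate of the diagonal. So it contains a dense open subset of $\Alb_X\times\Alb_X$, and we conclude by transitivity.
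\end{proof}

\subsection{Affine varieties}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose a log smooth compactification $(W,D)$ of $V$ such that $D$ is the support of an effective ample divisor $A$. By Theorem \ref{thm:CT}, $K_W+D$ is pseudoeffective. For small rational $\varepsilon>0$ and general $A'\sim_{\bQ}A$, the boundary $D-\varepsilon A+\varepsilon A'$ is klt, big, and $\bQ$--linearly equivalent to $D$. By \cite{BCHM}, a $(K_W+D)$--MMP therefore ends with a dlt pair $(X,\Delta)$ such that $K_X+\Delta$ is semiample. In particular, $\overline{\kappa}(V)\geq0$.

Let $q\colon X\to Y$ be the fibration defined by $K_X+\Delta$. Its general fiber has dimension $e=\dim V-\overline{\kappa}(V)$. It carries a klt log Calabi--Yau structure with big boundary, so it is of Fano type.

Since $W\dashrightarrow X$ is a birational contraction, regular functions on $V$ are regular on $X\setminus\Delta$. We obtain a birational morphism $X\setminus\Delta\to V$ that contracts no divisor. As $V$ is smooth, it is an open immersion. So we are in case (b) of Setup \ref{setup}.

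Proposition \ref{prop:torus} now gives $\tV$ and the torus action, and $\tV\to V$ is \'etale by purity of the branch locus. If $\overline{\kappa}(V)=0$, a general orbit is closed and has dimension $\dim V$. It is then all of $\tV$.
\end{proof}

\section{Examples}

The first two examples show that neither the cover nor the exceptional subsets in Theorem \ref{thmA} can be omitted.

\begin{example}\label{ex:cover}
This pair appears in \cite[Section 3]{BFPT}. Let $E$ be an elliptic curve and $a\in E$ a point of order two. Let $(X,\Delta)$ be the quotient of $(\bP^1,\{0\}+\{\infty\})\times E$ by $(t,x)\mapsto(t^{-1},x+a)$. Its klt locus has the \'etale cover $\bG_m\times E$, so it contains no affine line. The vector field $t\,\partial/\partial t$ changes sign under the involution. Hence the torus acts on the double cover but not on $X$.
\end{example}

\begin{example}
Let $Z$ be a general quintic threefold containing a plane $L$. It has sixteen nodes, at which $L$ is not $\bQ$--Cartier. Put
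\[
V=\Spec_Z\bigoplus_{k\in\bZ}\cO_Z(kL).
\]
Adding the two projective small resolutions of $Z$ as divisors at zero and at infinity gives a log Calabi--Yau pair with klt locus $V$. Away from the nodes, $V\to Z$ is a principal $\bG_m$--bundle. Near a node, it is analytically the quotient of $\bA^4$ by the action with weights $(1,1,-1,-1)$. So the vertical affine lines sweep out two planes over each node, and $V$ is line-free in codimension one. The bundle structure does not extend over the nodes.
\end{example}

The last example shows that the hypothesis cannot be relaxed in Theorem \ref{thmC} to allow even two divisors of lines.

\begin{example}
Let $V=\{xy\neq1\}\subseteq\bA^2$. It is the complement in $\bP^2$ of a conic and a transverse line, so $\overline{\kappa}(V)=0$. The unit $xy-1$ is constant on every affine line, so the two coordinate axes are the only ones. The Euler characteristic of $V$ is $1$. Hence no finite \'etale cover of $V$ is a torus.
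\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[BFPT24]{BFPT} F.~Bernasconi, S.~Filipazzi, Zs.~Patakfalvi and N.~Tsakanikas, \emph{A strong counterexample to the log canonical Beauville--Bogomolov decomposition}, with an appendix by N.~M\"uller, arXiv:2407.17260.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019).

\bibitem[CT26]{CT26} J.-C.~Chen and H.-H.~Tseng, \emph{On rational curves relative to a divisor}, arXiv:2611.05809.

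\bibitem[CG25]{CG25} T.~Collins and H.~Guenancia, \emph{Log Calabi--Yau manifolds: holomorphic tensors, stability and universal cover}, preprint, 2025.

\bibitem[DLB22]{DLB22} S.~Druel and F.~Lo Bianco, \emph{Numerical characterization of some toric fiber bundles}, Math. Z. \textbf{300} (2022).

\bibitem[Gon13]{Gon13} Y.~Gongyo, \emph{Abundance theorem for numerically trivial log canonical divisors of semi-log canonical pairs}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[Gue26]{Gue26} H.~Guenancia, \emph{Irreducible log Calabi--Yau pairs}, arXiv:2612.26317.

\bibitem[HP19]{HP19} A.~H\"oring and T.~Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019).

\bibitem[Jel93]{Jel93} Z.~Jelonek, \emph{The set of points at which a polynomial map is not proper}, Ann. Polon. Math. \textbf{58} (1993).

\bibitem[Kaw85]{Kaw85} Y.~Kawamata, \emph{Minimal models and the Kodaira dimension of algebraic fiber spaces}, J. Reine Angew. Math. \textbf{363} (1985).

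\bibitem[KM99]{KM99} S.~Keel and J.~McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999), no.~669.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KL09]{KL09} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. \textbf{270}, Birkh\"auser, 2009.

\bibitem[KX16]{KX16} J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. \textbf{205} (2016).

\bibitem[LZ17]{LZ17} S.~Lu and D.-Q.~Zhang, \emph{Positivity criteria for log canonical divisors and hyperbolicity}, J. Reine Angew. Math. \textbf{726} (2017).

\bibitem[R\"os26]{Ros26} L.~R\"osler, \emph{On the birational isotriviality of the Albanese morphism of a log Calabi--Yau pair with a torus action}, arXiv:2602.20027.

\bibitem[Sva19]{Sva19} R.~Svaldi, \emph{Hyperbolicity for log canonical pairs and the cone theorem}, Selecta Math. (N.S.) \textbf{25} (2019).

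\bibitem[Xu26]{Xu26} Z.~Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Zal75]{Zal75} L.~Zalcman, \emph{A heuristic principle in complex function theory}, Amer. Math. Monthly \textbf{82} (1975).

\bibitem[Zha06]{Zha06} Q.~Zhang, \emph{Rational connectedness of log $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006).

\bibitem[Zhu26]{Zhu26} Y.~Zhu, \emph{On quasi-Albanese morphisms for log canonical Calabi--Yau pairs II}, arXiv:2610.32782.

\end{thebibliography}

\end{document}
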